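\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Rigidity for central extensions of surface groups]{Integrable measure equivalence rigidity for central extensions of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma_g$ be a surface group of genus $g\geq 2$ and $\tilde\Gamma_g$ its canonical central extension. Das and Tessera proved that $\tilde\Gamma_g$ and $\Gamma_g\times\Z$ are not $L^1$-measure equivalent. We determine the $L^1$-measure equivalence classes of both groups: a finitely generated group which is $L^1$-measure equivalent to one of them is virtually isomorphic to it. This persists under integrability conditions weaker than $L^1$. We also find the exact threshold between the two groups: for concave $\varphi$ and $\psi$, they admit a $(\varphi,\psi)$-integrable coupling if and only if both $\int_1^\infty\varphi(t)t^{-2}dt$ and $\int_1^\infty\psi(t)t^{-2}dt$ are finite.
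\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gr} defined \textit{measure equivalence} (ME) by abstracting the relation between two lattices of one locally compact group. A basic problem is to list the groups that are equivalent to a given one. Furman \cite{Fu} solved it for lattices in higher rank simple Lie groups, and Monod and Shalom \cite{MS} obtained rigidity theorems for products by means of bounded cohomology. For surface groups the list is very long, but it collapses when the cocycles of the coupling are required to be integrable. Indeed, Bader, Furman and Sauer \cite{BFS} showed that a group which is \textit{integrable measure equivalent} (IME) to a surface group is a cocompact lattice of the hyperbolic plane, up to a finite kernel. Rigidity theorems under integrability assumptions were later found for free groups by Bowen \cite{Bo}, and for right-angled Artin groups with finite outer automorphism group by Horbez and Huang \cite{HH}.

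Our starting point is the theorem of Das and Tessera \cite{DT} that the canonical central extension $\tilde\Gamma_g$ of a surface group $\Gamma_g$ is not IME to $\Gamma_g\times\Z$, even though these groups are quasi-isometric and have a coupling which is $L^p$ for all $p<1$. Since then, Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLMT} have introduced finer scales of integrability, and thresholds have been located for several families of amenable groups. We refer to Correia \cite{Co} for critical exponents, to Delabie, Llosa Isenrich and Tessera \cite{DLT} for nilpotent groups, and to Jiao \cite{Ji} for iterated logarithmic thresholds between free abelian groups. As far as we know, \cite{DT} has remained the best result on $\tilde\Gamma_g$ and $\Gamma_g\times\Z$.

Here we compare each of these two groups with \textit{all} finitely generated groups, and we compute the exact integrability threshold between them, in both directions. We begin by fixing the terminology.

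\subsection{Central extensions up to virtual isomorphism}\label{ss:groups}
By a \textit{surface group} we mean a group
$$\Gamma_g=\langle x_1,y_1,\ldots,x_g,y_g\mid R\rangle,\qquad R=[x_1,y_1]\cdots[x_g,y_g],\quad g\geq2,$$
which we always regard as a cocompact lattice in $G=\PSL(2,\R)$. Its central extensions by $\Z=\langle z\rangle$ are the groups $\Gamma_{g,n}$, $n\in\Z$, in which the relation becomes $R=z^n$. Thus $\Gamma_{g,0}=\Gamma_g\times\Z$, and by definition $\tilde\Gamma_g=\Gamma_{g,1}$.

\textit{Virtual isomorphism} is the equivalence relation generated by passing to finite index subgroups and to quotients by finite normal subgroups. For $n\neq0$, the elements $x_i,y_i$ generate a copy of $\tilde\Gamma_g$ of index $|n|$ in $\Gamma_{g,n}$. Moreover $\Gamma_g$ has finite index in $\Gamma_2$, and $\Gamma_{g,g-1}$ has finite index in $\tilde\Gamma_2$. So, for any fixed $g$, a central extension by $\Z$ of a surface group or of a non-abelian free group of finite rank is virtually isomorphic to one of
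\begin{equation}\label{eq:three}
\tilde\Gamma_g,\qquad \Gamma_g\times\Z,\qquad \F_2\times\Z .
\end{equation}

\subsection{Quantitative measure equivalence}
Let $\Gamma$ and $\Lambda$ be finitely generated groups, with word lengths $|\cdot|$. A \textit{coupling from $\Gamma$ to $\Lambda$} consists of commuting measure-preserving actions on a nonzero standard $\sigma$-finite measure space $(\Omega,m)$, together with fundamental domains of finite measure, $X$ for $\Lambda$ and $Y$ for $\Gamma$. Its cocycles $\alpha:\Gamma\times X\to\Lambda$ and $\beta:\Lambda\times Y\to\Gamma$, and the induced actions on $X$ and $Y$, are determined by
$$\gamma\cdot x=\alpha(\gamma,x)\gamma x\in X,\qquad \lambda\cdot y=\beta(\lambda,y)\lambda y\in Y.$$

A \textit{gauge} is a nonzero, continuous, concave, non-decreasing function $\varphi$ on $[0,\infty)$ with $\varphi(0)=0$. As in \cite{DKLMT}, we speak of a \textit{$(\varphi,\psi)$-coupling} if all the functions $\varphi(|\alpha(\gamma,\cdot)|)$ and $\psi(|\beta(\lambda,\cdot)|)$ are integrable. IME is the case $\varphi(t)=\psi(t)=t$, while a bounded gauge imposes no condition. We call $\varphi$ \textit{divergent} if
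$$\int_1^\infty\frac{\varphi(t)}{t^2}\,dt=\infty,$$
and \textit{convergent} otherwise. Only large values of $t$ matter. For instance $t$ and $t/\log t$ are divergent, whereas $t/(\log t)^{1+\eps}$ is convergent for $\eps>0$.

The proofs are more naturally phrased with the following notion. A measurable function $u\geq0$ on a finite measure space is \textit{thin} if
$$\liminf_{T\to\infty}\eps_u(T)=0,\qquad\text{where}\quad \eps_u(T)=\frac1T\int\min(u,T)^2 .$$
The cocycle $\alpha$ is \textit{thin} if $\sum_{s\in S}|\alpha(s,\cdot)|$ is thin, where $S$ is a finite symmetric generating set of $\Gamma$. This holds when $\alpha$ is $\varphi$-integrable for some divergent $\varphi$. It also holds when the \textit{tails} $m\{x\in X:|\alpha(\gamma,x)|>t\}$ are $o(1/t)$ (Lemma \ref{lem:thin}).

\subsection{Main results}

Our main result is the following rigidity theorem.

\begin{thm}\label{thm:rigid}
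Let $\Gamma$ be either $\tilde\Gamma_g$ or $\Gamma_g\times\Z$, and let $\Lambda$ be any finitely generated group. Suppose that there is a $(\varphi,\psi)$-coupling from $\Gamma$ to $\Lambda$, where the gauge $\varphi\circ\psi$ is divergent. Then $\Lambda$ is virtually isomorphic to $\Gamma$.
\end{thm}

Since virtually isomorphic groups have a coupling with bounded cocycles, we obtain a complete description of the two IME classes.

\begin{cor}
A finitely generated group is IME to $\tilde\Gamma_g$ if and only if it is virtually isomorphic to $\tilde\Gamma_g$. The same holds for $\Gamma_g\times\Z$.
\end{cor}

Theorem \ref{thm:rigid} does not require either cocycle to be integrable: it applies to $\varphi(t)=\psi(t)=t/\sqrt{\log t}$. For $\psi(t)=t$ its hypothesis is optimal, because $\F_2\times\Z$ is a counterexample for every convergent $\varphi$ (Proposition \ref{prop:free}). We do not know whether it is optimal for other $\psi$.

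The second theorem locates the threshold between the two groups themselves.

\begin{thm}\label{thm:sharp}
In any coupling between $\tilde\Gamma_g$ and $\Gamma_g\times\Z$, neither of the two cocycles is thin. There is a coupling in which both have tails $O(1/t)$. Consequently, a $(\varphi,\psi)$-coupling from $\tilde\Gamma_g$ to $\Gamma_g\times\Z$ exists if and only if $\varphi$ and $\psi$ are both convergent.
\end{thm}

The argument of \cite{DT} shows that the cocycle with values in $\Gamma_g\times\Z$ is not integrable. It relies on the homomorphism $\Gamma_g\times\Z\to\Z$, and so does not apply to the other cocycle. What is new in Theorem \ref{thm:sharp} is the pair of obstructions. The optimal coupling is the one from \cite[\S5]{DT}, which rests on a computation of Shalom \cite{Sh}.

Two ingredients of the proofs can be stated separately.

\subsection{A vanishing result for thin functions}
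Call a product $s_1\cdots s_\ell$ in a group \textit{balanced} if its indices are partitioned into pairs $\{i,j\}$ with $s_j=s_i^{-1}$. The relator $R$ is an example.

\begin{prop}\label{prop:vanish}
Let a countable group $\Gamma$ act on a probability space $(X,\mu)$ preserving $\mu$, let $Z$ be a central subgroup, and let $s_1\cdots s_\ell\in Z$ be a balanced product. Let $B_1,\ldots,B_\ell$ be $Z$-invariant real measurable functions such that $B_i+s_iB_j=0$ for each pair $\{i,j\}$, and assume that
$$h=\sum_{j=1}^\ell s_1\cdots s_{j-1}B_j$$
is integrable. If $\sum_j|B_j+s_j\eta-\eta|$ is thin for some real measurable function $\eta$, then $\int h\,d\mu=0$.
\end{prop}

For integrable $B_j$ this is obvious, since the integrals cancel in pairs. In general we exponentiate and work with unitary operators. The same method gives a quantitative Hilbert space counterpart (Proposition \ref{prop:center}) of the sublinearity of cocycles along the center, which is proved in \cite[Proposition 1.4]{DT} following \cite{ANT}.

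\subsection{One-sided tautness}
We write $\bar\gamma$ for the image of an element $\gamma$ of a central extension in the underlying surface group. The latter acts on the boundary $S^1$ of the hyperbolic plane $\HH$.

\begin{thm}\label{thm:taut}
Let $\Gamma$ and $\Gamma'$ be central extensions of surface groups by cyclic groups, possibly trivial. Let $\Omega$ be a coupling from $\Gamma$ to $\Gamma'$ whose cocycle $\alpha:\Gamma\times X\to\Gamma'$ is thin. Then there is a measurable map $\Psi:\Omega\to\Homeo(S^1)$ such that, almost everywhere,
$$\Psi(\gamma\gamma'\omega)=\bar\gamma\,\Psi(\omega)\,\bar\gamma'^{-1}\qquad(\gamma\in\Gamma,\ \gamma'\in\Gamma').$$
\end{thm}

When the centers are trivial and both cocycles are integrable, this is the tautness theorem of \cite{BFS}. As in that paper, $\Psi$ comes from the equality case of a Milnor--Wood inequality. The difference lies in the proof that equality holds: we use Proposition \ref{prop:vanish} and Poincar\'e duality, and we need no assumption on $\beta$.

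\subsection{Organization}
Section \ref{sec:prelim} collects preliminaries on couplings and cochains. Proposition \ref{prop:vanish} is proved in \S\ref{sec:unitary}. Theorems \ref{thm:taut}, \ref{thm:sharp} and \ref{thm:rigid} are then proved in this order, in \S\ref{sec:taut}, \S\ref{sec:sharp} and \S\ref{sec:rigid}. In \S\ref{sec:further} we draw consequences for surface groups and for central extensions of hyperbolic groups.

\section{Couplings and cochains}\label{sec:prelim}

Groups act on functions by $(\gamma u)(\omega)=u(\gamma^{-1}\omega)$, and identities between measurable maps are meant almost everywhere. In a coupling from $\Gamma$ to $\Lambda$, we identify functions on $X$ with $\Lambda$-invariant functions on $\Omega$, and functions on $Y$ with $\Gamma$-invariant ones. The normalized restrictions of $m$ to $X$ and $Y$ are denoted by $\mu$ and $\nu$. The letter $C$ stands for constants that may change from line to line.

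\subsection{Integrability}
Gauges are subadditive. So if $\beta$ is $\psi$-integrable, the cocycle identity provides $C_0>0$ such that
\begin{equation}\label{eq:linear}
\int_Y\psi(|\beta(\lambda,y)|)\,d\nu(y)\leq C_0|\lambda|\qquad(\lambda\in\Lambda).
\end{equation}
Likewise $|\beta(\lambda,y)|\leq C|\lambda|$ if $\beta$ is \textit{bounded}, meaning that each $|\beta(\lambda,\cdot)|$ is essentially bounded.

Couplings $\Omega_1$ from $\Gamma$ to $\Lambda$ and $\Omega_2$ from $\Lambda$ to $\Gamma'$ can be composed \cite[Appendix A]{BFS}. The result is the quotient of $\Omega_1\times\Omega_2$ by the diagonal action of $\Lambda$. Its cocycles are defined on the product spaces $X_1\times X_2$ and $Y_1\times Y_2$ by
\begin{equation}\label{eq:compose}
\alpha_2(\alpha_1(\gamma,x_1),x_2)\qquad\text{and}\qquad\beta_1(\beta_2(\gamma',y_2),y_1).
\end{equation}

\begin{lem}\label{lem:thin}
Let $u\geq0$ be a measurable function on a probability space $(X,\mu)$.
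\begin{enumerate}[(i)]
\item If $u$ is thin and $u_1,\ldots,u_k$ have the same law as $u$, then $C(1+u_1+\cdots+u_k)$ is thin.
\item If $\varphi(u)$ is integrable for a divergent gauge $\varphi$, or if $\mu(u>t)=o(1/t)$, then $u$ is thin.
\item If $\mu(u>t)=O(1/t)$, then $\varphi(u)$ is integrable for every convergent gauge $\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $v$ in (i) satisfies $\eps_v(T)\leq C'(T^{-1}+\eps_u(T))$, which proves (i). By Fubini's theorem, $\varphi$ is divergent if and only if $\int_1^\infty\varphi'(T)\,dT/T=\infty$. As $\int\varphi(u)\,d\mu=\int_0^\infty\varphi'(t)\mu(u>t)\,dt$, we get (iii). For $t>0$, concavity gives
$$\int_0^\infty\frac{\min(t,T)^2}{T^2}\,\varphi'(T)\,dT\leq\varphi(t)+t\varphi'(t)\leq2\varphi(t).$$
Hence $\int_0^\infty\eps_u(T)\varphi'(T)\,dT/T\leq2\int\varphi(u)\,d\mu$, and the first half of (ii) follows. The second half follows from $\eps_u(T)=\frac2T\int_0^Tt\,\mu(u>t)\,dt$.
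\end{proof}

By (i) and the cocycle identity, if $\alpha$ is thin then so is $C(1+\sum_j|\alpha(\gamma_j,\cdot)|)$ for any finite family $(\gamma_j)$. In particular thinness does not depend on the generating sets.

\subsection{The center}
The next lemma is a form of a result of Monod and Shalom \cite{MS}; compare \cite[Theorem 1.5]{DT}. We include a proof by the method of Adams \cite{Ad}.

\begin{lem}\label{lem:center}
Let $\Omega$ be a coupling from $\Gamma$ to $\Lambda$, let $Z$ be a central subgroup of $\Gamma$, and let $\Lambda\to H$ be a surjection onto a torsion-free non-elementary hyperbolic group. Then there is a measurable map $\Omega\to H$ which is $Z$-invariant and $\Lambda$-equivariant.
\end{lem}

\begin{proof}
Call a measurable map on a $Z\times\Lambda$-invariant set \textit{admissible} if it is $Z$-invariant and $\Lambda$-equivariant. Translates of admissible maps by $\Gamma$ are admissible. By exhaustion there is, up to null sets, a largest set carrying an admissible map to $H$, and it is $\Gamma$-invariant. If its complement is not null, we replace $\Omega$ by this complement and look for a contradiction.

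The $\Lambda$-equivariant maps $\Omega\to\Prob(\partial H)$ form a weak-$*$ compact convex subset of the dual of $L^1(X,C(\partial H))$, on which the abelian group $Z$ acts affinely and continuously. So there are admissible maps $\tau:\Omega\to\Prob(\partial H)$.

We claim that for any such $\tau$, the support of $\tau(\omega)$ has at most two points almost everywhere. The group $H$ acts freely and properly on the space of distinct triples in $\partial H$, so this space has a Borel equivariant map to $H$. Where the support has three points or more, this map sends $\tau(\omega)^{\otimes3}$ to a nonzero finite measure on $H$. Its atoms of maximal mass form a finite non-empty subset of $H$. As $H$ acts freely on such subsets, we obtain an admissible map to $H$, and the claim follows.

Admissible maps are stable under countable convex combinations. We can therefore choose $\tau$ so that the integral over $X$ of the cardinality of its support is maximal. Averaging $\tau$ with its translates shows that the support of $\tau(\omega)$ is $\Gamma$-invariant. Integrating over $Y$ the uniform measure on this support gives an $H$-invariant probability measure on $\partial H$, which is impossible.
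\end{proof}

\subsection{The area cocycle}\label{ss:cochains}
All cochains are homogeneous and alternating, and $\delta$ is the coboundary operator. Let $a(u_0,u_1,u_2)$ be the signed area of the geodesic triangle with vertices $u_i\in\overline\HH=\HH\cup S^1$. This is a $G$-invariant $2$-cocycle with $|a|\leq\pi$. On distinct triples of $S^1$ it equals $\pm\pi$, according to their cyclic order. We extend $a$ to $\Prob(\overline\HH)$ by integration. We fix $o\in\HH$, and identify a surface group $Q<G$ with its orbit $Qo$.

Write the relator of $Q$ as a balanced product $s_1\cdots s_{\ell}$, and put $w_j=s_1\cdots s_j$ and
$$c=\sum_{j=1}^{\ell}(1,w_{j-1},w_j).$$
This chain represents the fundamental class, and $V=a(c)\neq0$ is, up to sign, the area of $Q\backslash\HH$. For a $1$-cochain $b$ we have
\begin{equation}\label{eq:stokes}
\delta b(c)=\sum_jb(w_{j-1},w_j).
\end{equation}
We shall use three standard facts.

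\begin{enumerate}[(A)]
\item (Poincar\'e duality, \cite[VIII.10]{Br}.) Let $M$ be an $\R Q$-module. An equivariant $2$-cocycle $\kappa:Q^3\to M$ is the coboundary of an equivariant $1$-cochain if and only if $\kappa(c)$ vanishes in the space of coinvariants $M_Q$.
\item (Prism formula.) Let $L$ be a $2$-cocycle on a set, and let $i_0,i_1$ be maps into this set with the same domain. Then $i_1^*L-i_0^*L=\delta b$, where $b$ is the antisymmetrization of
$$(u,v)\mapsto L(i_0u,i_1u,i_1v)-L(i_0u,i_0v,i_1v).$$
\item Let $b$ be an equivariant $1$-cochain on a finitely generated group, with values in an isometric Banach module. If $\delta b$ is bounded, then $\|b(\gamma_0,\gamma_1)\|\leq C|\gamma_0^{-1}\gamma_1|$. This follows by induction on the word length.
\end{enumerate}

\begin{lem}\label{lem:prism}
Let $\Delta$ be a countable group with a surjection $\gamma\mapsto\bar\gamma$ onto $Q$, and with a measure-preserving action on a probability space $(X,\mu)$. Let $i^0_x,i^1_x:Q\to\Prob(\overline\HH)$ depend measurably on $x$. Suppose that for every $\gamma\in\Delta$ and almost every $x$ there is $h\in G$ such that $i^j_{\gamma x}(\bar\gamma q)=h\,i^j_x(q)$ for all $q\in Q$ and $j=0,1$. Then
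$$\int_X(i^0_x)^*a(c)\,d\mu(x)=\int_X(i^1_x)^*a(c)\,d\mu(x).$$
\end{lem}

\begin{proof}
Apply (B) for each $x$ and integrate. The difference of the two sides is $\delta b(c)$ for a $Q$-invariant real cochain $b$. By (\ref{eq:stokes}) this equals $\sum_jb(1,s_j)=0$.
\end{proof}

\section{Unitary representations and central extensions}\label{sec:unitary}

This section rests on an elementary estimate: a balanced product changes a matrix coefficient only to second order.

\begin{lem}\label{lem:balanced}
Let $W=U_1\cdots U_\ell$ be a balanced product of unitary operators. Then for every vector $v$,
$$|\Re\langle Wv-v,v\rangle|+|\Im\langle Wv,v\rangle|\leq\ell^2\max_j\|U_jv-v\|^2.$$
\end{lem}

\begin{proof}
Let $d=\max_j\|U_jv-v\|$. The first term equals $\frac12\|Wv-v\|^2\leq\frac12\ell^2d^2$. For a unitary $U$ put $\chi(U)=\Im\langle Uv,v\rangle$. Then $\chi(U^{-1})=-\chi(U)$, and
$$|\chi(UU')-\chi(U)-\chi(U')|=|\Im\langle U'v-v,U^{-1}v-v\rangle|\leq\|Uv-v\|\,\|U'v-v\|.$$
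By induction, $|\chi(W)-\sum_j\chi(U_j)|\leq\frac12\ell(\ell-1)d^2$. The sum vanishes because the product is balanced.
\end{proof}

\subsection{Proof of Proposition \ref{prop:vanish}}
Let $u=\sum_j|B_j+s_j\eta-\eta|$. For $T>0$, define unitary operators $U_j$ on $L^2(X)$ and a vector $v$ by
$$U_jf=e^{iB_j/T}\,s_jf,\qquad v=e^{i\eta/T}.$$
The hypothesis on pairs says that $W=U_1\cdots U_\ell$ is balanced. Moreover $Wf=e^{ih/T}f$ whenever $f$ is $Z$-invariant. Pointwise we have $|U_jv-v|\leq2\min(u/T,1)$, so that $\|U_jv-v\|^2\leq4\eps_u(T)/T$.

Each $U_j$ commutes with $Z$, hence with the conditional expectation $P$ onto the $Z$-invariant functions. Therefore $\|U_jPv-Pv\|^2\leq4\eps_u(T)/T$ as well. Lemma \ref{lem:balanced}, applied to $Pv$, gives
$$\Big|\int_XT\sin(h/T)\,|Pv|^2\,d\mu\Big|\leq4\ell^2\eps_u(T).$$
We have $|Pv|\leq1$, and $Pv\to1$ in $L^2$ as $T\to\infty$. By dominated convergence the left-hand side tends to $|\int h\,d\mu|$. The lower limit of the right-hand side is $0$. \qed

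\subsection{Displacement along the center}

\begin{prop}\label{prop:center}
Let $\Gamma$ be a group with a finite symmetric generating set $S$, and let $z\in[\Gamma,\Gamma]$ be central in $\Gamma$. There is a constant $C$ such that, for every unitary representation $\pi$ of $\Gamma$, every vector $v$ and every $n\geq1$,
$$\|\pi(z^n)v-v\|^2\leq Cn\sum_{s\in S}\|\pi(s)v-v\|^2.$$
\end{prop}

\begin{proof}
The spectral projections of $\pi(z)$ commute with $\pi(\Gamma)$, and both sides are additive over invariant orthogonal decompositions. So we may assume that $\Im\zeta$ does not change sign on the support of the spectral measure $\sigma$ of $\pi(z)$ at $v$. The element $z$ is a balanced product of some number $\ell$ of elements of $S$. By Lemma \ref{lem:balanced},
$$\int|\zeta-1|\,d\sigma\leq\Big|\int\Re(\zeta-1)\,d\sigma\Big|+\Big|\int\Im\zeta\,d\sigma\Big|\leq\ell^2\sum_{s\in S}\|\pi(s)v-v\|^2.$$
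It remains to note that $|\zeta^n-1|^2\leq2n|\zeta-1|$ on the unit circle.
\end{proof}

\section{Proof of Theorem \ref{thm:taut}}\label{sec:taut}

Let $\Omega$ be a coupling from $\Gamma$ to $\Gamma'$, where $Q=\Gamma/Z$ and $Q'=\Gamma'/Z'$ are surface groups and $Z,Z'$ are central and cyclic. Let $c,V$ and $c',V'$ be attached to $Q$ and $Q'$ as in \S\ref{ss:cochains}. A set or a function on $\Omega$ is simply called \textit{invariant} if it is $\Gamma\times\Gamma'$-invariant. We denote by $E_X$ and $E_Y$ the conditional expectations from $L^1(X,\mu)$ and $L^1(Y,\nu)$ onto the invariant functions.

Lemma \ref{lem:center} provides $Z\times Z'$-invariant maps $p:\Omega\to Q$ and $p':\Omega\to Q'$, equivariant under $\Gamma$ and $\Gamma'$ respectively. Define $f_\omega:Q\to Q'$ and $f'_\omega:Q'\to Q$ by
$$f_\omega(\bar\gamma)=p'(\gamma^{-1}\omega),\qquad f'_\omega(\bar\gamma')=p(\gamma'^{-1}\omega).$$
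They satisfy
\begin{equation}\label{eq:equiv}
f_{\gamma\gamma'\omega}(\bar\gamma q)=\bar\gamma'f_\omega(q),\qquad f'_{\gamma\gamma'\omega}(\bar\gamma'q')=\bar\gamma f'_\omega(q').
\end{equation}
The normalized \textit{Euler numbers} of the coupling are the invariant functions
$$e=\frac1V\,E_X\big[f_\omega^*a(c)\big],\qquad e'=\frac1{V'}\,E_Y\big[(f'_\omega)^*a(c')\big].$$

The maps $f_\omega$ need not inherit any integrability from $\alpha$, so we also keep track of the original fundamental domain. Let $\hat f_\omega(\gamma)\in\Gamma'$ be defined by $\gamma^{-1}\omega\in\hat f_\omega(\gamma)X$, and let $k_\omega(\gamma)$ be its image in $Q'$. These maps on $\Gamma$ satisfy the analogue of (\ref{eq:equiv}), and as functions on $X$,
\begin{equation}\label{eq:hat}
|\hat f_\omega(1)^{-1}\hat f_\omega(\gamma)|=|\alpha(\gamma^{-1},\omega)|.
\end{equation}

\subsection{The Milnor--Wood inequality}
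The following lemma uses no integrability. It is in substance the cocycle version of the Milnor--Wood--Ghys phenomenon from \cite{BFS}; see also \cite{Io} for the averaging argument. We give the proof since the centers have to be carried along.

\begin{lem}\label{lem:MW}
We have $|e|\leq1$ and $|e'|\leq1$. If $|e|=1$ almost everywhere, then there is a map $\Psi$ as in Theorem \ref{thm:taut}.
\end{lem}

\begin{proof}
The action of $Q$ on $S^1$, with the Lebesgue class, is amenable, and $Z$ is abelian. So the actions of $\Gamma$ on $S^1$ and on $X\times S^1$ are amenable \cite[\S4.3]{Zi}. Hence there are measures $\tau_\omega(\xi)\in\Prob(S^1)$, depending measurably on $(\omega,\xi)\in\Omega\times S^1$, such that
\begin{equation}\label{eq:bdry}
\tau_{\gamma\gamma'\omega}(\bar\gamma\xi)=\bar\gamma'\tau_\omega(\xi).
\end{equation}
For $u\in\HH$ let $\sigma_u$ be the visual measure at $u$, and put $\tau_\omega(u)=\int\tau_\omega(\xi)\,d\sigma_u(\xi)$. Then (\ref{eq:bdry}) holds on $\HH$ too.

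Let $\Omega_0$ be a non-null invariant set, let $\mu_0$ be the normalized restriction of $\mu$ to $X\cap\Omega_0$, and let $e_0=\int e\,d\mu_0$. Put
$$K(u_0,u_1,u_2)=\int a\big(\tau_\omega(u_0),\tau_\omega(u_1),\tau_\omega(u_2)\big)\,d\mu_0(\omega).$$
This defines a bounded $Q$-invariant cocycle on $\HH$, which is the Poisson integral of the function given by the same formula on $(S^1)^3$. Lemma \ref{lem:prism}, applied to $f_\omega$ and $\tau_\omega|_Q$, shows that $K(c)=e_0V$.

By (A), the restriction of $K-e_0a$ to $Q$ is the coboundary of an invariant cochain. Apply (B) to the identity of $\HH$ and to a Borel $Q$-equivariant map $\HH\to Qo$ at bounded distance from it. We find that $K-e_0a=\delta b$ on $\HH$, where $b$ is Borel, $Q$-invariant, and bounded on pairs at bounded distance. Now average over $Q\backslash G$ with its invariant probability measure: put $\bar b(u_0,u_1)=\int b(hu_0,hu_1)\,dh$, and define $\bar K$ likewise. The cochain $\bar b$ is alternating and $G$-invariant. It vanishes, because any two points of $\HH$ are exchanged by an element of $G$. Thus $\bar K=e_0a$ on $\HH^3$.

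On the other hand, $G$ is transitive on positively ordered triples of $S^1$. So $\bar K=\theta a$ almost everywhere on $(S^1)^3$, for some $\theta\in[-1,1]$. Taking Poisson integrals and then suprema over $\HH^3$, we get
$$|e_0|\leq|\theta|\leq1.$$
As $\Omega_0$ is arbitrary, $|e|\leq1$. By symmetry $|e'|\leq1$.

Suppose now that $|e|=1$. It suffices to construct $\Psi$ on an invariant set $\Omega_0$ on which $e$ is constant. Then $\theta=\pm1$. An average of numbers in $[-\pi,\pi]$ equals $\pm\pi$ only if almost all of them do. So for almost every $\omega\in\Omega_0$,
\begin{equation}\label{eq:order}
a(\zeta_0,\zeta_1,\zeta_2)=\theta\,a(\xi_0,\xi_1,\xi_2)=\pm\pi\quad\text{almost surely},
\end{equation}
where the pairs $(\xi_i,\zeta_i)$ are independent with law $\int\delta_\xi\otimes\tau_\omega(\xi)\,d\sigma_o(\xi)$. In particular the law $\tau_\omega(o)$ of $\zeta_i$ has no atoms.

We claim that its support $A_\omega$ is the whole circle. Visual measures are mutually equivalent, so $A_{\gamma\gamma'\omega}=\bar\gamma'A_\omega$. Hence the distribution of $A_\omega$, for $\omega\in Y\cap\Omega_0$, is a finite $Q'$-invariant measure on the space of non-empty closed subsets of $S^1$. Let $q\in Q'\setminus\{1\}$. If $A_\omega$ misses the repelling point of $q$, then $q^nA_\omega$ converges to a singleton. Since $A_\omega$ is infinite, Poincar\'e recurrence shows that this almost never happens. Repelling points are dense, and the claim follows.

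Integrate (\ref{eq:order}) over the third pair. Almost surely, the $\sigma_o$-measure of the positive arc from $\xi_0$ to $\xi_1$ equals the $\tau_\omega(o)$-measure of the arc from $\zeta_0$ to $\zeta_1$ with orientation $\theta$. Both measures are atomless and have full support. Fixing a generic $(\xi_0,\zeta_0)$, we deduce that $\zeta_1=F_\omega(\xi_1)$ almost surely, for a homeomorphism $F_\omega$. In other words $\tau_\omega(\xi)=\delta_{F_\omega(\xi)}$ for almost every $\xi$. This determines $F_\omega$ uniquely and measurably. By (\ref{eq:bdry}), we can take $\Psi(\omega)=F_\omega^{-1}$.
\end{proof}

\subsection{The product of the two Euler numbers}

\begin{lem}\label{lem:product}
If $\alpha$ is thin, then $\int_Xe\,e'\,d\mu=1$.
\end{lem}

\begin{proof}
Let $M$ be the $Q'$-module of $Z'$-invariant functions in $L^\infty(Y,\R)$. We regard an equivariant $M$-valued cochain $\kappa$ on $Q'$ as a family of real cochains $\kappa_\omega$ satisfying $\kappa_{\gamma\gamma'\omega}(\bar\gamma'\,\cdot)=\kappa_\omega(\cdot)$. If $\kappa$ is a bounded equivariant $2$-cocycle, then $f_\omega^*\kappa_\omega(c)$ is a bounded function on $X$, and we put
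$$I(\kappa)=\int_Xf_\omega^*\kappa_\omega(c)\,d\mu(\omega).$$

\medskip
\noindent\textit{Step 1. If $\kappa(c')$ vanishes in $M_{Q'}$, then $I(\kappa)=0$.}
By (A) we have $\kappa=\delta b$ with $b$ equivariant, and by (C), $|b_\omega(q_0,q_1)|\leq C|q_0^{-1}q_1|$. Lift the letters of the relator of $Q$ to a balanced product $s_1\cdots s_\ell\in Z$ in $\Gamma$. Define functions on $X$ by
$$B_j(\omega)=b_\omega\big(f_\omega(1),f_\omega(\bar s_j)\big),\qquad\eta(\omega)=b_\omega\big(f_\omega(1),k_\omega(1)\big).$$
For $\gamma\in\Gamma$, (\ref{eq:equiv}) gives
$$\gamma B_j(\omega)=b_\omega\big(f_\omega(\bar\gamma),f_\omega(\bar\gamma\bar s_j)\big),\qquad\gamma\eta(\omega)=b_\omega\big(f_\omega(\bar\gamma),k_\omega(\gamma)\big).$$
So the $B_j$ are $Z$-invariant, and $B_i+s_iB_j=0$ for paired indices. By (\ref{eq:stokes}), the function $h$ of Proposition \ref{prop:vanish} is $f_\omega^*\kappa_\omega(c)$. Finally, dropping $\omega$ from the notation,
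\begin{align*}
B_j+s_j\eta-\eta={}&b\big(k(1),k(s_j)\big)+\kappa\big(f(1),f(\bar s_j),k(s_j)\big)\\
&-\kappa\big(f(1),k(1),k(s_j)\big).
\end{align*}
By (\ref{eq:hat}), this is at most $C(1+|\alpha(s_j^{-1},\cdot)|)$ in absolute value. Since $\alpha$ is thin, Proposition \ref{prop:vanish} applies and gives $I(\kappa)=0$.

\medskip
\noindent\textit{Step 2. For every bounded equivariant $2$-cocycle $\kappa$,}
\begin{equation}\label{eq:degree}
I(\kappa)=\frac V{V'}\int_Xe\;E_Y[\kappa(c')]\,d\mu .
\end{equation}
Let $D\subset\HH$ be a bounded Borel fundamental domain for $Q'$. For $q\in Q'$, let $a_q(q_0,q_1,q_2)$ be the signed area of the part of the triangle $(q_0,q_1,q_2)$ lying in $qD$. Each $a_q$ is a cocycle, and only finitely many of them are nonzero on a given triple. Moreover $\sum_qa_q=a$ and $\sum_q|a_q|\leq\pi$. Hence for $u\in M$,
$$\kappa^u=\frac1{V'}\sum_{q\in Q'}a_q\cdot qu$$
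is a bounded equivariant cocycle, and $\kappa^u(c')=u$ in $M_{Q'}$. Put $J(u)=I(\kappa^u)$. By Step 1, the bounded linear form $J$ is $Q'$-invariant, and $I(\kappa)=J(\kappa(c'))$ for every $\kappa$.

If $u_n\to0$ boundedly and almost everywhere, then $J(u_n)\to0$ by dominated convergence. So $J$ is given by a $Z'$-invariant density in $L^1(Y)$. This density is invariant because $J$ is, and therefore $J(u)=J(E_Yu)$. If $u$ is invariant, then $\kappa^u=ua/V'$, so that $J(u)=(V/V')\int_Xeu\,d\mu$. This proves (\ref{eq:degree}).

\medskip
\noindent\textit{Step 3.} Take $\kappa_\omega=(f'_\omega)^*a$. Then $E_Y[\kappa(c')]=V'e'$. Lemma \ref{lem:prism}, applied to $f'_\omega\circ f_\omega$ and to the identity of $Q$, shows that $I(\kappa)=a(c)=V$. So (\ref{eq:degree}) reads $V=V\int_Xee'\,d\mu$.
\end{proof}

Since $|e|,|e'|\leq1$, Lemma \ref{lem:product} shows that
\begin{equation}\label{eq:maximal}
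|e|=1\ \text{ almost everywhere, whenever $\alpha$ is thin.}
\end{equation}
Theorem \ref{thm:taut} now follows from Lemma \ref{lem:MW}. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

The last assertion of the theorem follows from the first two by Lemma \ref{lem:thin}. We treat the two cocycles separately, and then describe the optimal coupling.

\subsection{From the extension to the product}
This direction holds in greater generality. The final counting argument is adapted from \cite[\S4]{DT}.

\begin{prop}\label{prop:toproduct}
Let $\Gamma$ be a finitely generated group with a central element $z\in[\Gamma,\Gamma]$ of infinite order, and let $H$ be a torsion-free non-elementary hyperbolic group. In a coupling from $\Gamma$ to $\Lambda=H\times\Z$, the cocycle $\alpha$ is never thin.
\end{prop}

\begin{proof}
Normalize $m$ so that $m(X)=1$. Let $k:\Omega\to\Z$ be the $\Lambda$-equivariant map which vanishes on $X$. The functions $b(\gamma)=\gamma k-k$ are $\Lambda$-invariant and satisfy $b(\gamma_1\gamma_2)=b(\gamma_1)+\gamma_1b(\gamma_2)$. On $X$ we have $|b(\gamma)|\leq C|\alpha(\gamma^{-1},\cdot)|$. Suppose that $\alpha$ is thin. Then so is $u=\sum_{s\in S}|b(s)|$.

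Let $0\leq\theta\leq1/T$. Apply Proposition \ref{prop:center} to the representation $\pi(\gamma)f=e^{i\theta b(\gamma)}\,\gamma f$ on $L^2(X)$ and to the constant function $1$. This gives
$$\int_X|e^{i\theta b(z^n)}-1|^2\,d\mu\leq\frac{Cn}T\,\eps_u(T).$$
The mean of $|e^{i\theta t}-1|^2$ over $\theta\in[0,1/T]$ is $2-2(T/t)\sin(t/T)$, which is at least $1$ when $|t|\geq2T$. Hence
\begin{equation}\label{eq:slow}
\mu\big(|b(z^n)|\geq2T\big)\leq\frac{Cn}T\,\eps_u(T).
\end{equation}

Let $p:\Omega\to H$ be the $z$-invariant map given by Lemma \ref{lem:center}. Then $X'=\{p=1,\ k=0\}$ is another fundamental domain for $\Lambda$. Choose a non-null set $E\subset X'$ contained in a fundamental domain for $\Gamma$. The sets
$$z^{-n}\{\omega\in E:|b(z^n)(\omega)|<2T\},\qquad n\geq1,$$
are pairwise disjoint. They lie in $\{p=1,\ |k|<2T\}$, which has measure at most $4T+1$. Fix $A>0$ and sum over $n\leq AT$. By (\ref{eq:slow}),
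$$\lfloor AT\rfloor\big(m(E)-CA\,\eps_u(T)\big)\leq4T+1.$$
Letting $T\to\infty$ along a sequence with $\eps_u(T)\to0$, we get $A\,m(E)\leq4$. As $A$ is arbitrary, this is absurd.
\end{proof}

\subsection{From the product to the extension}
We use the notation of \S\ref{sec:taut} with $\Gamma=Q\times\Z$, $Q=\Gamma_g$ and $\Gamma'=\tilde\Gamma_g$. Suppose that $\alpha$ is thin. By (\ref{eq:maximal}), after restricting to a non-null invariant set we may assume that $e$ is a nonzero constant.

The class of the extension $\Gamma'\to Q'$ spans $H^2(Q',\R)$, and it vanishes when pulled back to $\Gamma'$. So the pull-back of $a$ to $\Gamma'$ equals $\delta r$ for an invariant real $1$-cochain $r$. Let $s_1\cdots s_\ell=1$ be the relator of $Q$, now viewed as a subgroup of $\Gamma$, and put
$$B_j(\omega)=r\big(\hat f_\omega(1),\hat f_\omega(s_j)\big).$$
As in Step 1 above, these are functions on $X$ with $B_i+s_iB_j=0$ for paired indices, and the corresponding function $h$ is $(k_\omega|_Q)^*a(c)$. By (C) and (\ref{eq:hat}), $\sum_j|B_j|$ is thin. Proposition \ref{prop:vanish}, for the group $Q$ with $Z$ trivial and $\eta=0$, gives
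$$\int_X(k_\omega|_Q)^*a(c)\,d\mu=0.$$
But by Lemma \ref{lem:prism}, applied with $\Delta=Q$ to $k_\omega|_Q$ and $f_\omega$, this integral equals $eV\neq0$. So $\alpha$ is not thin.

\subsection{A coupling with tails $O(1/t)$}
We revisit the construction of \cite{Sh} and \cite[\S5]{DT}, keeping track of the tails.

\begin{prop}\label{prop:free}
There is a coupling from $\Gamma_g$ to $\F_2$ in which $\alpha$ has tails $O(1/t)$ and $\beta$ is bounded. There are also such couplings from $\Gamma_g\times\Z$ to $\F_2\times\Z$, and from $\tilde\Gamma_g$ to $\F_2\times\Z$.
\end{prop}

\begin{proof}
Realize $\F_2$ as the level two congruence subgroup of $\PSL(2,\Z)$. It has an ideal quadrilateral $D$ as fundamental domain, and it is freely generated by the side pairings. Then $|\lambda|$ is the number of edges of the tiling $\F_2D$ which separate $D$ from $\lambda D$. Let $\F_2$ act on $G$ on the left, and $\Gamma_g$ on the right. We take $Y$ relatively compact, so that $\beta$ is bounded, and $X=\{x\in G:xo\in D\}$.

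Fix $\gamma\in\Gamma_g$. Then $|\alpha(\gamma,x)|$ is the number of edges crossed by the geodesic segment from $xo$ to $x\gamma^{-1}o$, whose length does not depend on $x$. This number is bounded when $xo$ stays in a compact set. Put one of the cusps of $D$ at infinity in the upper half-plane. The only edges that reach large heights are regularly spaced vertical lines. So if $xo$ has large height $t$, the segment crosses at most $Ct$ edges. The part of $D$ above height $t$ has area $O(1/t)$, which gives the tail bound. The second coupling is the product of this one with $\Z$.

For the third, let $\tilde G$ be the universal cover of $G$. The preimage of $\F_2$ is isomorphic to $\F_2\times\Z$. The preimage of $\Gamma_g$ is $\Gamma_{g,2g-2}$, the fundamental group of the unit tangent bundle. So $\tilde\Gamma_g$ is a cocompact lattice in $\tilde G$, and we get a coupling on $\tilde G$ with $\beta$ bounded. The translation number $\rot:\tilde G\to\R$ is a continuous quasi-morphism, and it increases by $1$ under multiplication by a generator of the center \cite{Gh}. As a fundamental domain for $\F_2\times\Z$, take the lifts $x$ of points of $X$ with $0\leq\rot(x)<1$. The resulting cocycle $\tilde\alpha(\gamma,x)$ projects to $\alpha(\bar\gamma,\bar x)$, and its translation number is bounded in terms of $\gamma$. Every $(\lambda,n)\in\F_2\times\Z$ satisfies $|n|\leq|\rot(\lambda,n)|+C|\lambda|$. Hence $|\tilde\alpha(\gamma,x)|\leq C|\alpha(\bar\gamma,\bar x)|+C_\gamma$.
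\end{proof}

Compose the coupling from $\tilde\Gamma_g$ to $\F_2\times\Z$ with the reverse of the one from $\Gamma_g\times\Z$ to $\F_2\times\Z$. In both formulas (\ref{eq:compose}), the inner cocycle has tails $O(1/t)$ and the outer one is bounded. So both cocycles of the composition have tails $O(1/t)$, and Theorem \ref{thm:sharp} is proved. \qed

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

Let $\Omega$ be a $(\varphi,\psi)$-coupling from $\Gamma$ to $\Lambda$, normalized by $m(Y)=1$. Let $Z$ be the center of $\Gamma$, and $Q=\Gamma/Z=\Gamma_g$. Gauges grow at most linearly and are subadditive, so the divergence of $\varphi\circ\psi$ implies that of $\varphi$ and that of $\psi$.

We first make $\Lambda$ act on the circle. We then use volume growth to show that this action has discrete image and virtually cyclic kernel, and we conclude with Theorem \ref{thm:sharp}.

\subsection{An action on the circle}
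This step follows Furman's method \cite{Fu}, in the form given in \cite{BFS}.

\begin{lem}\label{lem:rho}
There are a homomorphism $\rho:\Lambda\to\Homeo(S^1)$ and a measurable map $\Phi:\Omega\to\Homeo(S^1)$ such that $\Phi(\gamma\lambda\omega)=\bar\gamma\,\Phi(\omega)\rho(\lambda)^{-1}$.
\end{lem}

\begin{proof}
Compose $\Omega$ with its reverse. We get a coupling from $\Gamma$ to $\Gamma$ with cocycle $\beta(\alpha(\gamma,x),y)$. By Jensen's inequality and (\ref{eq:linear}),
$$\iint\varphi\circ\psi\big(|\beta(\alpha(\gamma,x),y)|\big)\,d\nu(y)\,d\mu(x)\leq\int\varphi\big(C_0|\alpha(\gamma,x)|\big)\,d\mu(x)<\infty .$$
So this cocycle is thin. Theorem \ref{thm:taut} yields $\Psi:\Omega^2\to\Homeo(S^1)$ with
$$\Psi(\gamma_1\lambda\omega_1,\gamma_2\lambda\omega_2)=\bar\gamma_1\Psi(\omega_1,\omega_2)\bar\gamma_2^{-1}.$$

Consider the map
$$\Theta(\omega_1,\omega_2,\omega_3)=\Psi(\omega_1,\omega_2)\Psi(\omega_2,\omega_3)\Psi(\omega_1,\omega_3)^{-1}.$$
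It is invariant under the diagonal action of $\Lambda$, and under $\Gamma$ acting on $\omega_2$ or on $\omega_3$. These actions together have the fundamental domain $X\times Y\times Y$, of finite measure. The action of $\Gamma$ on $\omega_1$ conjugates $\Theta$. So the law of $\Theta$ is a probability measure on the Polish group $\Homeo(S^1)$ which is invariant under conjugation by $Q$.

Let $q\in Q\setminus\{1\}$ have repelling and attracting points $q^-$ and $q^+$. By Poincar\'e recurrence, almost surely $q^{n}\Theta q^{-n}\to\Theta$ along some sequence $n\to\infty$. Evaluating at $q^-$ gives $\Theta(q^-)\in\{q^-,q^+\}$. The pairs $(q^-,q^+)$ are dense in $S^1\times S^1$, so $\Theta$ is almost surely the identity.

Fix a generic $\omega_3$ and put $\Phi(\omega)=\Psi(\omega,\omega_3)$. Then $\Phi(\gamma\omega)=\bar\gamma\Phi(\omega)$ and $\Psi(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. The $\Lambda$-invariance of $\Psi$ now says that $\Phi(\lambda\omega)^{-1}\Phi(\omega)$ is essentially independent of $\omega$. Its value $\rho(\lambda)$ is multiplicative in $\lambda$.
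\end{proof}

\subsection{A growth estimate}

\begin{lem}\label{lem:growth}
\begin{enumerate}[(i)]
\item There is a compact set $K\subset\Homeo(S^1)$ such that $\rho(\Lambda)\subset K^{-1}QK$.
\item For a compact set $L\subset\Homeo(S^1)$, let $n_L(r)$ be the number of $\lambda\in\Lambda$ with $|\lambda|\leq r$ and $\rho(\lambda)\in L$. Then
$$\liminf_{r\to\infty}\frac{n_L(r)}{r^2}=0.$$
\end{enumerate}
\end{lem}

\begin{proof}
Choose a compact set $K$ and a finite set $A\subset\Lambda$ such that $Y_0=Y\cap\Phi^{-1}(K)\cap AX$ has measure at least $3/4$. For each $\lambda$, the set $Y_\lambda$ of $y\in Y_0$ with $\lambda\cdot y\in Y_0$ has measure at least $1/2$. By Lemma \ref{lem:rho},
\begin{equation}\label{eq:conj}
\overline{\beta(\lambda,y)}=\Phi(\lambda\cdot y)\,\rho(\lambda)\,\Phi(y)^{-1}\in K\rho(\lambda)K^{-1}\qquad(y\in Y_\lambda).
\end{equation}
This proves (i).

The group $Q$ is closed and discrete in $\Homeo(S^1)$, so $Q\cap KLK^{-1}$ is finite. The center $Z$ is undistorted in $\Gamma$; for $\tilde\Gamma_g$ this is seen with the quasi-morphism $\rot$. Hence for $t\geq1$ the set
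$$D_t=\{\gamma\in\Gamma:|\gamma|\leq t,\ \bar\gamma\in KLK^{-1}\}$$
has at most $Ct$ elements.

Put $r=\psi(t)/(4C_0)$, and suppose that $|\lambda|\leq r$ and $\rho(\lambda)\in L$. By (\ref{eq:linear}) and Markov's inequality, $|\beta(\lambda,y)|\leq t$ outside a set of measure at most $1/4$. Together with (\ref{eq:conj}), this shows that $\beta(\lambda,y)\in D_t$ on a subset of $Y_0$ of measure at least $1/4$. In other words,
$$m(\lambda Y_0\cap D_t^{-1}Y)\geq1/4.$$
Since $Y_0\subset AX$, almost every point belongs to at most $|A|$ of the sets $\lambda Y_0$. Summing over $\lambda$, we obtain
$$n_L\big(\psi(t)/(4C_0)\big)\leq4|A|\,|D_t|\leq Ct.$$
As $\psi$ is divergent, $\psi(t)/\sqrt t$ is unbounded as $t\to\infty$, and (ii) follows.
\end{proof}

\subsection{The image and the kernel}
A subgroup of $\Homeo(S^1)$ is a \textit{convergence group} if each of its sequences has a subsequence $(h_n)$ of one of the following two kinds. Either $(h_n)$ converges in $\Homeo(S^1)$, or there are points $\xi^+,\xi^-$ such that $h_n^{\pm1}\to\xi^\pm$ locally uniformly on $S^1\setminus\{\xi^\mp\}$. Every orientation-preserving convergence group is conjugate in $\Homeo(S^1)$ to a subgroup of $G$. This is due to Tukia \cite{Tu}, Gabai \cite{Ga} and Casson--Jungreis \cite{CJ} for discrete groups, and to Hinkkanen \cite{Hi} for non-discrete ones.

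Let $N$ be the kernel of $\rho$.

\begin{lem}\label{lem:image}
The group $\rho(\Lambda)$ has a finite index subgroup $H$ which is a surface group or a non-abelian free group of finite rank.
\end{lem}

\begin{proof}
Since $Q$ is a convergence group, so is $\rho(\Lambda)$, by Lemma \ref{lem:growth}(i). Conjugating $\rho$ does not affect Lemma \ref{lem:growth}(ii), so we may assume that the orientation-preserving part of $\rho(\Lambda)$ lies in $G$. By Selberg's lemma it has a torsion-free subgroup $H$ of finite index.

By Lemma \ref{lem:growth}(ii) with $L=\{1\}$, finitely generated subgroups of $N$ have subexponential growth, so $N$ is amenable. The group $\Lambda$ is not amenable, being ME to $\Gamma$. Thus $H$ is not amenable. The Lie algebra of its closure is normalized by $H$, and proper nonzero subalgebras of $\mathfrak{sl}(2,\R)$ have solvable normalizers in $G$. So $H$ is either discrete or dense in $G$.

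Suppose that $H$ is dense. Elliptic elements form an open set, so $H$ contains two elliptic elements $h_1,h_2$ with different fixed points in $\HH$. Both have infinite order. The elements $h_1^ih_2^j$ with $0\leq i,j\leq r$ are then distinct. They lie in a compact set independent of $r$, and they have preimages in $\Lambda$ of length at most $Cr$. This contradicts Lemma \ref{lem:growth}(ii). So $H$ is a finitely generated, torsion-free, non-amenable Fuchsian group, as required.
\end{proof}

\begin{lem}\label{lem:kernel}
The group $N$ is infinite and virtually cyclic.
\end{lem}

\begin{proof}
We first show that $N$ is finitely generated, by an argument that goes back to Milnor \cite{Mi}. Let $N_r$ be the subgroup generated by the elements of $N$ of length at most $r$ in $\Lambda$. Since $\Lambda/N$ is finitely presented, $N$ is the normal closure of some $N_{r_0}$. The conjugate of $N_r$ by a generator of $\Lambda$ lies in $N_{r+2}$. So if $N_r=N_{r+2}$ for some $r\geq r_0$, then $N_r$ is normal and equals $N$.

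Otherwise, for each $j\geq1$ there is $\lambda_j\in N\setminus N_{r_0+2j-2}$ with $|\lambda_j|\leq r_0+2j$. The $2^k$ products $\lambda_1^{i_1}\cdots\lambda_k^{i_k}$ with $i_j\in\{0,1\}$ are distinct, as one sees from the last index at which two of them differ. They have length at most $k(r_0+2k)$. This contradicts Lemma \ref{lem:growth}(ii).

So $N$ is finitely generated. By Lemma \ref{lem:growth}(ii) again, for some $r\geq 1$ its ball of radius $r$ has fewer than $(r+1)(r+2)/2$ elements. A group with this property is virtually cyclic \cite{WD}.

Finally, $\Omega$ is also a coupling from $\Gamma$ to $\Lambda_1=\rho^{-1}(H)$. Lemma \ref{lem:center} gives a $Z$-invariant, $\Lambda_1$-equivariant map $p:\Omega\to H$. If $N$ were finite, $p^{-1}(1)$ would be a $Z$-invariant set of finite positive measure. This is impossible, since $Z$ is infinite and acts with a fundamental domain.
\end{proof}

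\subsection{End of the proof}
Let $N^0$ be the maximal finite normal subgroup of $N$. Then $N/N^0$ is infinite cyclic or infinite dihedral. In both cases it has a characteristic subgroup isomorphic to $\Z$ which is its own centralizer. The centralizer of this subgroup in $\Lambda_1/N^0$ has index at most $2$, and it is a central extension by $\Z$ of a finite index subgroup of $H$. By \S\ref{ss:groups}, $\Lambda$ is virtually isomorphic to one of the three groups (\ref{eq:three}).

Let $\Gamma'$ be the member of the pair $\{\tilde\Gamma_g,\Gamma_g\times\Z\}$ other than $\Gamma$. Suppose that $\Lambda$ is virtually isomorphic to $\Gamma'$ or to $\F_2\times\Z$. In both cases there is a coupling from $\Lambda$ to $\Gamma'$ whose $\Gamma'$-valued cocycle is bounded; in the second case we use Proposition \ref{prop:free}. Composing with $\Omega$, we get a coupling from $\Gamma$ to $\Gamma'$ whose $\Gamma'$-valued cocycle is $\varphi$-integrable, hence thin. This contradicts Theorem \ref{thm:sharp}. Therefore $\Lambda$ is virtually isomorphic to $\Gamma$, and $H$ is a surface group. \qed

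\section{Further results}\label{sec:further}

\subsection{Surface groups}
The rigidity theorem of \cite{BFS} for surface groups also extends below $L^1$.

\begin{cor}
Let $\Lambda$ be a finitely generated group with a $(\varphi,\psi)$-coupling from $\Gamma_g$ to $\Lambda$, where $\varphi\circ\psi$ is divergent. Then $\Lambda$ is virtually isomorphic to $\Gamma_g$. For $\psi(t)=t$, this fails for every convergent $\varphi$.
\end{cor}

\begin{proof}
Take the product of the coupling with $\Z$. By \S\ref{sec:rigid}, there is a homomorphism $\rho$ on $\Lambda\times\Z$ whose kernel $N$ is virtually cyclic and whose image contains a surface group of finite index. Surface groups have trivial center, so $\rho(\Z)$ is finite. Hence $\rho(\Lambda)$ has finite index in the image. Moreover $N\cap\Z$ is infinite, so it has finite index in $N$, and $N\cap\Lambda$ is finite. The last assertion follows from Proposition \ref{prop:free}.
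\end{proof}

\subsection{Central extensions of hyperbolic groups}

\begin{cor}
Let $\tilde H$ be a central extension by $\Z$ of a torsion-free non-elementary hyperbolic group $H$. There is a coupling from $\tilde H$ to $H\times\Z$ with $\alpha$ thin if and only if $\tilde H$ embeds in $H\times\Z$ with finite index.
\end{cor}

\begin{proof}
Suppose that such a coupling exists. By Proposition \ref{prop:toproduct}, the central subgroup $\Z$ injects into the abelianization of $\tilde H$. So some homomorphism $\tilde H\to\Z$ is injective on it. Together with the projection to $H$, this gives the embedding. The converse is clear.
\end{proof}

\subsection{A question}
Some assumption on $\psi$ is needed in Theorem \ref{thm:rigid}. Indeed, by \cite{DKLMT} there is a coupling from $\Z$ to $\Z^2$ with $\alpha$ integrable, and hence one from $\Gamma_g\times\Z$ to $\Gamma_g\times\Z^2$. However, the composition $\varphi\circ\psi$ is only used in Lemma \ref{lem:rho}, and the rest of the proof needs no more than the divergence of $\varphi$ and of $\psi$. We leave open whether these two separate conditions imply the conclusion of Theorem \ref{thm:rigid}.

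\begin{thebibliography}{DKLMT}

\bibitem[Ad]{Ad} S. Adams. Indecomposability of equivalence relations generated by word hyperbolic groups. Topology 33 (1994).

\bibitem[ANT]{ANT} T. Austin, A. Naor, R. Tessera. Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces. Groups Geom. Dyn. 7 (2013).

\bibitem[BFS]{BFS} U. Bader, A. Furman, R. Sauer. Integrable measure equivalence and rigidity of hyperbolic lattices. Invent. Math. 194 (2013), 313--379.

\bibitem[Bo]{Bo} L. Bowen. Integrable orbit equivalence rigidity for free groups. Israel J. Math. 221 (2017), 471--480.

\bibitem[Br]{Br} K. S. Brown. Cohomology of groups. Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[CJ]{CJ} A. Casson, D. Jungreis. Convergence groups and Seifert fibered 3-manifolds. Invent. Math. 118 (1994).

\bibitem[Co]{Co} C. Correia. On the absence of quantitatively critical measure equivalence couplings. arXiv:2411.07689.

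\bibitem[DT]{DT} K. Das, R. Tessera. Integrable measure equivalence and the central extension of surface groups. Groups Geom. Dyn. 10 (2016). arXiv:1405.2667.

\bibitem[DKLMT]{DKLMT} T. Delabie, J. Koivisto, F. Le Ma\^itre, R. Tessera. Quantitative measure equivalence between amenable groups. Ann. H. Lebesgue 5 (2022).

\bibitem[DLT]{DLT} T. Delabie, C. Llosa Isenrich, R. Tessera. $L^p$ measure equivalence of nilpotent groups. arXiv:2505.17865.

\bibitem[Fu]{Fu} A. Furman. Gromov's measure equivalence and rigidity of higher rank lattices. Ann. of Math. 150 (1999).

\bibitem[Ga]{Ga} D. Gabai. Convergence groups are Fuchsian groups. Ann. of Math. 136 (1992).

\bibitem[Gh]{Gh} \'E. Ghys. Groups acting on the circle. Enseign. Math. 47 (2001).

\bibitem[Gr]{Gr} M. Gromov. Asymptotic invariants of infinite groups. London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Hi]{Hi} A. Hinkkanen. Abelian and nondiscrete convergence groups on the circle. Trans. Amer. Math. Soc. 318 (1990).

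\bibitem[HH]{HH} C. Horbez, J. Huang. Integrable measure equivalence rigidity of right-angled Artin groups via quasi-isometry. arXiv:2309.12147.

\bibitem[Io]{Io} A. Iozzi. Bounded cohomology, boundary maps, and rigidity of representations into $\Homeo_+(S^1)$ and $\mathrm{SU}(1,n)$. In Rigidity in dynamics and geometry, Springer, 2002.

\bibitem[Ji]{Ji} C. Jiao. Sharp iterated-logarithmic thresholds for quantitative measure and orbit equivalence between integer lattices. arXiv:2609.15816.

\bibitem[Mi]{Mi} J. Milnor. Growth of finitely generated solvable groups. J. Differential Geom. 2 (1968).

\bibitem[MS]{MS} N. Monod, Y. Shalom. Orbit equivalence rigidity and bounded cohomology. Ann. of Math. 164 (2006).

\bibitem[Sh]{Sh} Y. Shalom. Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group. Ann. of Math. 152 (2000).

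\bibitem[Tu]{Tu} P. Tukia. Homeomorphic conjugates of Fuchsian groups. J. Reine Angew. Math. 391 (1988).

\bibitem[WD]{WD} A. J. Wilkie, L. van den Dries. An effective bound for groups of linear growth. Arch. Math. 42 (1984).

\bibitem[Zi]{Zi} R. J. Zimmer. Ergodic theory and semisimple groups. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
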